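\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[The partial $C^0$-estimate without curvature bounds]{Moser-Trudinger type
inequalities and Tian's partial $C^0$-estimate without curvature bounds}
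\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Tian's partial $C^0$-estimate on Fano manifolds, assuming only a bound
on one exponential moment of the Ricci potential. The estimate also holds on
singular Fano varieties and in a twisted form, which covers all metrics with a
positive lower bound on the Ricci curvature in the sense of currents. It is
deduced from a compactness theorem: metrized Fano varieties of degree bounded
from below which satisfy a uniform exponential integrability inequality
subconverge, under one fixed anti-pluricanonical embedding, to a Fano variety.
The proof uses pluripotential theory and birational geometry in place of
Cheeger-Colding theory. As applications we show that blow-up limits for
Monge-Amp\`ere equations of mean field type have analytic singularities, under
hypotheses of Brezis-Merle type, and that almost K\"ahler-Einstein Fano
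varieties subconverge to K\"ahler-Einstein ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On the two-sphere, the loss of compactness in Moser's inequality and in the
Nirenberg problem is accounted for by a finite dimensional object, the M\"obius
group. On a Fano manifold $X$ of dimension $n$ the corresponding principle is
the \emph{partial $C^0$-estimate}, which originates in Tian's work on complex
surfaces \cite{ti}. Let $\phi$ be a metric on $-K_X$ with positive curvature
$\omega=dd^c\phi$ and let $\sigma$ be a probability measure on $X$. If $(s_a)$
is a basis of $H^0(X,-kK_X)$ which is orthonormal for the norm
$\int_X|s|^2e^{-k\phi}d\sigma$, the Bergman function is
\[
\rho_k(\phi,\sigma):=\sum_a|s_a|^2e^{-k\phi}.
\]
The estimate asserts that
\begin{equation}\label{eq:pc0}
C^{-1}\le\rho_k\le C\quad\text{on }X,
\end{equation}
with $k$ and $C$ uniform over a given class of pairs $(X,\phi)$. Thus $\phi$
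stays at a bounded distance from the algebraic metric
$\frac1k\log\sum|s_a|^2$, however it degenerates. Estimates of this kind are at
the core of the original proofs of the Yau-Tian-Donaldson conjecture for Fano
manifolds \cite{cds,ti2}.

In their work on Aubin's ``hypoth\`ese fondamentale'', Berman and Berndtsson
\cite{bb} used an upper bound on the Bergman kernel, valid when
$\Ric\omega\ge t\omega$ with $t>0$, to obtain Moser-Trudinger inequalities with
universal constants. They asked whether there is a universal lower bound as
well \cite[Section 2.3]{bb}. Here we argue in the opposite direction and derive
\eqref{eq:pc0} from an inequality of Moser-Trudinger type. It turns out that
neither a curvature bound nor the smoothness of $X$ is needed.

\subsection{Statement of the main results}

\subsubsection{The partial $C^0$-estimate}

By a \emph{Fano variety} we mean a normal complex projective variety $X$ with
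klt singularities such that $-K_X$ is $\Q$-Cartier and ample. Its degree is
$V:=(-K_X)^n$. A bounded plurisubharmonic (psh) metric $\phi$ on $-K_X$ defines
two probability measures,
\[
MA(\phi):=V^{-1}(dd^c\phi)^n,\qquad \nu_\phi:=e^{-\phi}\Big/\int_Xe^{-\phi},
\]
which agree precisely when $\phi$ is K\"ahler-Einstein. Given $t\in\,]0,1]$,
$q\in\,]1,\infty[$ and $\Lambda\ge1$, we consider the following condition on
$\phi$: there is a psh metric $\psi$ on $-K_X$ such that $e^{-t\phi-(1-t)\psi}$
has finite mass and
\begin{equation}\label{eq:hyp}
MA(\phi)=F\sigma,\qquad \|F\|_{L^q(\sigma)}\le\Lambda,\qquad
\sigma:=\frac{e^{-t\phi-(1-t)\psi}}{\int_Xe^{-t\phi-(1-t)\psi}}.
\end{equation}

\begin{thm}\label{thm:main}
Given $n$, $V_0>0$ and $t,q,\Lambda$ as above, there are a positive integer $k$
and a constant $C$ with the following property. If $X$ is an $n$-dimensional
Fano variety of degree at least $V_0$ and $\phi$ is a bounded psh metric on
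$-K_X$ satisfying \eqref{eq:hyp}, then $-kK_X$ is a very ample line bundle and
\[
C^{-1}\le\rho_k(\phi,MA(\phi))\le C,\qquad C^{-1}\le\rho_k(\phi,\nu_\phi)\le C
\]
on all of $X$.
\end{thm}

For manifolds the assumption on the degree is automatic. There are two main
special cases.
\begin{enumerate}
\item[(a)] Let $t=1$ and write $\nu_\phi=e^hMA(\phi)$, so that $h$ is the
normalized Ricci potential. Then \eqref{eq:hyp} amounts to a bound on
$\int_Xe^{-\epsilon h}MA(\phi)$ for one $\epsilon>0$. This involves no
derivatives of $h$, whereas $\Ric\omega=\omega+dd^ch$.
\item[(b)] Let $F=1$. Then \eqref{eq:hyp} is the inequality
$\Ric\omega\ge t\omega$ in the sense of currents.
\end{enumerate}
The adjoint Bergman measure considered in \cite{bb} is, at level $k+1$, equal
to $\rho_k(\phi,\nu_\phi)\nu_\phi$. By the theorem it is uniformly comparable
to $e^hMA(\phi)$.

\subsubsection{Exponential integrability and compactness}

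Let $PSH(\phi)$ be the set of functions $u$ such that $\phi+u$ is a psh metric.
We say that a probability measure $\sigma$ satisfies the \emph{Skoda inequality}
$S(\alpha,A)$ relative to $\phi$ if
\begin{equation}\label{eq:skoda}
\int_Xe^{-\alpha(u-\sup_Xu)}d\sigma\le A\quad\text{for all }u\in PSH(\phi).
\end{equation}
Theorem \ref{thm:main} is the combination of the next two results.

\begin{thm}\label{thm:skoda}
If $\phi$ satisfies \eqref{eq:hyp}, then $MA(\phi)$ and $\nu_\phi$ satisfy
$S(\alpha,A)$ relative to $\phi$, for some $\alpha,A>0$ depending only on
$n,t,q,\Lambda$.
\end{thm}

\begin{thm}\label{thm:compact}
Given $n$, $V_0>0$ and $\alpha>0$ there is a positive integer $k$ such that the
following holds for every $A$. Consider all pairs $(X,\phi)$, where $X$ is an
$n$-dimensional Fano variety of degree at least $V_0$ and $\phi$ is a bounded
psh metric on $-K_X$ with $\int_Xe^{-\phi}=1$, such that $\nu_\phi$ satisfies
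$S(\alpha,A)$ relative to $\phi$.
\begin{enumerate}
\item $-kK_X$ is a very ample line bundle and
$C^{-1}\le\rho_k(\phi,\nu_\phi)\le C$, where $C$ depends only on
$n,V_0,\alpha,A$.
\item Let $(X_i,\phi_i)$ be a sequence of such pairs, embedded by orthonormal
bases of $H^0(X_i,-kK_{X_i})$. Along a subsequence, $X_i$ converges to a Fano
variety $X_\infty$, embedded by $|-kK_{X_\infty}|$, and $\phi_i$ converges to a
bounded psh metric $\phi_\infty$ on $-K_{X_\infty}$ with
$\int_{X_\infty}e^{-\phi_\infty}=1$.
\end{enumerate}
\end{thm}

The varieties converge as cycles, with multiplicity one. Hence they converge
smoothly along the regular locus of $X_\infty$, and the metrics converge in
$L^1_{loc}$ on a Zariski open subset of it. Note that Theorem \ref{thm:compact}
makes no assumption at all on $MA(\phi)$.

\subsubsection{Applications to Monge-Amp\`ere equations}

The first application describes the blow-up of solutions to mean field
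equations, under hypotheses of the type used by Brezis and Merle \cite{bm} in
the plane.

\begin{cor}\label{cor:bm}
Let $X$ be a Fano manifold, $\omega=dd^c\phi_0\in c_1(X)$ a K\"ahler form, $dV$
a volume form and $0<\gamma\le1$. Let $u_j$ be bounded $\omega$-psh functions
such that
\[
(\omega+dd^cu_j)^n=f_je^{-\gamma u_j}dV,\qquad 0\le f_j\le\Lambda,\qquad
\int_Xe^{-\gamma u_j}dV\le\Lambda .
\]
Then there are $k$, $C$ and bases $(s_a^{(j)})$ of $H^0(X,-kK_X)$ such that
\[
\Big|u_j-\frac1k\log\sum_a|s^{(j)}_a|^2e^{-k\phi_0}\Big|\le C\quad\text{for all }j.
\]
In particular, every $L^1$-limit point of $u_j-\sup_Xu_j$ has analytic
singularities: it equals $\frac1k\log\sum|s_a|^2e^{-k\phi_0}+O(1)$ for some
sections $s_a$ of $-kK_X$.
\end{cor}

The second concerns metrics which are close to K\"ahler-Einstein only at the
level of volume forms.

\begin{cor}\label{cor:ke}
Let $X_i$ be $n$-dimensional Fano varieties of degree at least $V_0$, with
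bounded psh metrics $\phi_i$ such that $\int e^{-\phi_i}=1$ and
$MA(\phi_i)=F_ie^{-\phi_i}$. Assume that $\int|F_i-1|^qe^{-\phi_i}\to0$ for some
$q>1$. Then a subsequence converges, as in Theorem \ref{thm:compact}, to a Fano
variety with a K\"ahler-Einstein metric $\phi_\infty$.
\end{cor}

\subsection{Relations to previous results}

\subsubsection*{The partial $C^0$-estimate}

For K\"ahler-Einstein manifolds the estimate is due to Tian \cite{ti} when
$n=2$ and to Donaldson-Sun \cite{ds} in general. It was extended to conical
K\"ahler-Einstein metrics in \cite{cds,ti2}, to Aubin's continuity path by
Sz\'ekelyhidi \cite{sz}, to solitons by Phong-Song-Sturm \cite{pss} and to the
K\"ahler-Ricci flow by Chen-Wang \cite{cw}. Liu-Sz\'ekelyhidi \cite{ls} proved
it for polarized manifolds with a lower bound on the Ricci curvature and an
upper bound on the diameter (see also \cite{zh}). This contains case (b) above
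for smooth $X$ and $\omega$, and it is the closest earlier result. All of these
proofs go through the structure theory of Gromov-Hausdorff limits.

To our knowledge, case (a) is new already for smooth metrics with bounded Ricci
potential, and case (b) is new for general singular Fano varieties. The result
for the flow is contained in case (a), by Perelman's bound on the Ricci
potential \cite{st}. On the other hand, we treat only the anti-canonical
polarization, we say nothing about Gromov-Hausdorff limits, and our constant $C$
is not effective.

\subsubsection*{Boundedness and families}

Jiang \cite{ji} showed, using Birkar's work \cite{bi1,bi2}, that Fano varieties
whose degree and $\alpha$-invariant are bounded from below form a bounded
family. Theorem \ref{thm:compact}, which relies on these results, is a version
for varieties equipped with a metric. Uniform estimates along a \emph{given}
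convergent family of varieties were proved in \cite{dgg,pt}; here the
convergent family has to be produced. For $F_i=1$, the algebraic content of
Corollary \ref{cor:ke} is known from the properness of K-moduli \cite{lxz}.

The paper \cite{bb} also poses conjectures on the sharp Moser-Trudinger
inequality and on radial symmetry in the ball. For these, see the recent papers
\cite{dwwz,cm}.

\subsection{Outline of the proofs}

Theorem \ref{thm:skoda} starts from the geodesic argument of \cite{bb}, based
on Berndtsson's convexity theorem \cite{be}. The resulting inequality controls
$u$ from below in terms of its mean. To replace the mean by the supremum we use
an iteration in the spirit of Ko\l odziej \cite{kol}, with envelopes as in
Guedj-Lu \cite{gl}.

For Theorem \ref{thm:compact} we take a sequence $(X_i,\phi_i)$, embedded by
orthonormal sections of $-mK_{X_i}$. The limit cycle could have several
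components. The Skoda inequality forces the measures $\nu_{\phi_i}$ to
concentrate on one irreducible subvariety $Y_m$, and it bounds the vanishing
orders of linear forms on $Y_m$. A lattice point count, borrowed from the
theory of Okounkov bodies \cite{lm}, shows that $Y_m$ accounts for almost all
of the degree (Section \ref{sec:ring}). From this we obtain sections $s_i$ of
$-mK_{X_i}$ with $\int|s_i|^{-2/m}$ bounded (Section \ref{sec:int}). In the limit
they give a pluricanonical form of finite mass. By the connectedness argument
of Koll\'ar-Shokurov and the minimal model program, used as in \cite{lx,blx},
our subvariety is then birational to a Fano degeneration with controlled
singularities. Birkar's boundedness theorem gives a level $k$ at which $Y_k$
\emph{is} this degeneration, so that there are no other components (Section
\ref{sec:limit}).

\subsection{Notation and preliminaries}

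We use additive notation for line bundles and metrics. Lebesgue measure in a
chart is denoted by $\lambda$. Pluripotential theory on $X$ is understood on a
resolution, where $-K_X$ is semi-positive and big; see \cite{begz,bbegz}. For
bounded $u\in PSH(\phi)$ the energy is
\[
\E_\phi(u):=\frac1{(n+1)V}\sum_{j=0}^n\int_Xu\,(dd^c(\phi+u))^j\wedge(dd^c\phi)^{n-j}.
\]
It is affine along bounded geodesics and satisfies
\begin{equation}\label{eq:concave}
\int_Xu\,MA(\phi+u)\le\E_\phi(u)\le\int_Xu\,MA(\phi).
\end{equation}
We write $P(\cdot)$ for the largest psh metric lying below a given metric. The
following lemma is well known (compare \cite{ddl,gl}).

\begin{lem}\label{lem:env}
Let $\phi_0,\phi_1$ be bounded psh metrics, $p\ge1$ and
$\chi:=P(p\phi_0-(p-1)\phi_1)$. Then
\[
MA(\chi)\le p^n\,1_{\{\chi=p\phi_0-(p-1)\phi_1\}}MA(\phi_0).
\]
\end{lem}

\begin{proof}
The obstacle is bounded and quasi-continuous, so $MA(\chi)$ is carried by the
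contact set \cite[Section 2]{ddl}. The psh metric
$\chi':=\frac1p\chi+(1-\frac1p)\phi_1$ lies below $\phi_0$ and equals $\phi_0$
on the contact set. On that set we therefore have
$p^{-n}MA(\chi)\le MA(\chi')\le MA(\phi_0)$.
\end{proof}

For $s\in H^0(X,-mK_X)$ put $|s|^2_\phi:=|s|^2e^{-m\phi}$. If $\sigma$ satisfies
$S(\alpha,A)$ and $s\ne0$, then taking $u=\frac1m\log|s|^2_\phi$ and using
Jensen's inequality gives
\begin{equation}\label{eq:sections}
\int_X|s|_\phi^{-2\alpha/m}d\sigma\le A\big(\sup|s|_\phi\big)^{-2\alpha/m},\qquad
\sup|s|^2_\phi\le A^{m/\alpha}\int_X|s|^2_\phi\,d\sigma .
\end{equation}
In particular $\rho_m(\phi,\sigma)\le A^{m/\alpha}$.

A rational $m$-canonical form $\theta=f\,(dz_1\wedge\dots\wedge dz_n)^m$ defines
a measure $|\theta|^{2/m}=|f|^{2/m}d\lambda$. Suppose that $X$ is normal and
projective and that $D:=-\frac1m\dv\theta$ is effective. Then $(X,D)$ is klt if
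and only if this measure is finite, and in that case all log discrepancies of
$(X,D)$ are at least $1/m$. We refer to \cite{km} for singularities of pairs
and will use the following results.
\begin{enumerate}
\item[(B1)] Fano varieties of dimension $n$ whose degree and $\alpha$-invariant
are bounded from below by positive constants form a bounded family \cite{ji}.
\item[(B2)] For $\epsilon>0$, the $\epsilon$-lc Fano varieties of dimension $n$
form a bounded family \cite{bi2}.
\item[(B3)] Let $(W,\Delta)$ be a klt pair, projective over a quasi-projective
base. If $\Delta$ is big and $K_W+\Delta$ is pseudo-effective, there is a log
terminal model, on which the log canonical divisor is semi-ample. If
$K_W+\Delta$ is big, there is a log canonical model \cite{bchm}.
\end{enumerate}
For a bounded family of Fano varieties there is an integer $r$ such that every
$-rK_X$ is a very ample line bundle, and only finitely many Hilbert polynomials
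occur (see \cite[Section 2]{bi1} and \cite{ko}). By Kawamata-Viehweg vanishing,
$h^0(X,-mK_X)=\chi(X,-mK_X)$ for all positive multiples $m$ of $r$.

\section{Uniform exponential integrability (proof of Theorem \ref{thm:skoda})}

In this section $\phi$ satisfies \eqref{eq:hyp}, $\mu:=MA(\phi)$ and
$\delta:=1-1/q$. Constants depend only on $n,t,q,\Lambda$. By H\"older's
inequality, every bounded function $g\ge0$ satisfies
\begin{equation}\label{eq:holder}
\int g\,d\mu\le\Lambda(\sup g)^{1-\delta}\Big(\int g\,d\sigma\Big)^\delta .
\end{equation}

\subsection{A Moser-Trudinger type inequality}

\begin{prop}\label{prop:mt}
If $u\in PSH(\phi)$ is bounded and non-negative, then
\[
\frac1{n+1}\int u\,d\mu\le\E_\phi(u)\le
\Lambda(\sup u)^{1-\delta}\Big(-\frac1t\log\int e^{-tu}d\sigma\Big)^\delta .
\]
\end{prop}

\begin{proof}
The first inequality holds because all terms in $\E_\phi(u)$ are non-negative.
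Let $\phi+u_\tau$, $0\le\tau\le1$, be the bounded geodesic from $\phi$ to
$\phi+u$. Then $0\le u_\tau\le\tau u$, and $u_\tau/\tau$ decreases to a function
$g$ with $0\le g\le u$ as $\tau\to0$. By \eqref{eq:concave},
$\E_\phi(u)=\E_\phi(u_\tau)/\tau\le\int(u_\tau/\tau)d\mu$. Hence
$\E_\phi(u)\le\int g\,d\mu$.

Berndtsson's theorem says that $-\log\int e^{-\phi_\tau}$ is convex along any
bounded subgeodesic $\phi_\tau$ on $-K_X$ (see \cite{be}, and
\cite[Appendix C]{bbegz} for singular $X$). Apply it to
$t(\phi+u_\tau)+(1-t)\max(\psi,\phi-j)$ and let $j\to\infty$. It follows that
$f(\tau):=-\log\int e^{-tu_\tau}d\sigma$ is convex. Since $f(0)=0$ we get
$t\int g\,d\sigma=f'(0)\le f(1)$. Now use \eqref{eq:holder}.
\end{proof}

Set
\[
G:=1+\sup\Big\{\sup_Xu-\int u\,d\mu:\ u\in PSH(\phi)\text{ bounded}\Big\}.
\]
This is finite by the Chern-Levine-Nirenberg inequality, since $\phi$ is
bounded. The task is to bound it uniformly.

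\begin{lem}\label{lem:tail}
For each $\epsilon\in\,]0,1]$ there is $c_\epsilon>0$ such that, for all bounded
$u\in PSH(\phi)$ and $s\ge0$, the set $E:=\{u\le\int u\,d\mu-\epsilon G-s\}$
satisfies $\sigma(E)\le e^{-c_\epsilon s}$ and
$\mu(E)\le\Lambda e^{-\delta c_\epsilon s}$.
\end{lem}

\begin{proof}
Assume $\int u\,d\mu=0$ and put $a:=\epsilon G+s$. The function $(u+a)_+$ has
$\mu$-mean at least $a$ and supremum at most $G+a\le2a/\epsilon$, and it
vanishes on $E$. Proposition \ref{prop:mt} gives
\[
\frac a{n+1}\le\Lambda(2a/\epsilon)^{1-\delta}\big(-t^{-1}\log\sigma(E)\big)^\delta .
\]
Thus $-\log\sigma(E)\ge c_\epsilon a$. The bound for $\mu$ follows from
\eqref{eq:holder}.
\end{proof}

\subsection{From the mean to the supremum}

\begin{prop}\label{prop:G}
$G$ is bounded by a constant depending only on $n,t,q,\Lambda$.
\end{prop}

\begin{proof}
Let $u\in PSH(\phi)$ be bounded with $\int u\,d\mu=0$, and put
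$I(c):=\int(u-c)_+d\mu$. We claim that there is $C_1$ such that, for all
$c\in\R$ and $p\ge1$,
\begin{equation}\label{eq:step}
I(c)\le\frac G{p^{n+1}}\quad\Longrightarrow\quad
I\Big(c+C_1G\,\frac{\log2p}p\Big)\le\frac G{(2p)^{n+1}}.
\end{equation}
Put $v:=P(\phi-p(u-c)_+)-\phi$. Apply Lemma \ref{lem:env} to $\phi_0=\phi$ and
$\phi_1=\phi+(u-c)_+$, with $p+1$ in place of $p$. Together with
\eqref{eq:concave} this gives
\[
\int v\,d\mu\ge\int v\,MA(\phi+v)\ge-p(p+1)^nI(c)\ge-2^nG .
\]
Write $c(s):=c+((2^n+1)G+s)/p$. On $\{u>c(s)\}$ we have
$v\le-p(u-c)\le\int v\,d\mu-G-s$. By Lemma \ref{lem:tail},
$\mu\{u>c(s)\}\le\Lambda e^{-\delta c_1s}$. Integrating in $s$ gives
$I(c(s))\le Ce^{-\delta c_1s}$. Since $G\ge1$, taking $s$ to be a large constant
times $\log2p$ proves \eqref{eq:step}.

Fix $p_0\ge1$ so large that
$C_1\sum_{j\ge0}(2^jp_0)^{-1}\log(2^{j+1}p_0)\le1/2$, and put
$\epsilon:=p_0^{-(n+1)}/2$. By Lemma \ref{lem:tail},
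\[
I(0)=\int(-u)_+d\mu\le\epsilon G+C_2,\qquad C_2:=\Lambda/(\delta c_\epsilon).
\]
Suppose that $G\ge C_2/\epsilon$. Then $I(0)\le Gp_0^{-(n+1)}$, and iterating
\eqref{eq:step} gives $I(G/2)=0$. So $u\le G/2$ almost everywhere for
$MA(\phi)$, and hence everywhere by the domination principle \cite{begz}. As $u$
was arbitrary, $G\le1+G/2$. In all cases $G\le\max(2,C_2/\epsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:skoda}]
By Lemma \ref{lem:tail} with $\epsilon=1$ and Proposition \ref{prop:G}, the
measures $\sigma$ and $\mu$ satisfy \eqref{eq:skoda} for bounded $u$, with
uniform $\alpha$ and $A$. The general case follows by monotone convergence.

Normalize $\psi$ so that $w:=\psi-\phi$ has supremum zero. Then
$\nu_\phi=e^{(1-t)w}\sigma/\int e^{(1-t)w}d\sigma$. By Jensen's inequality the
denominator is at least $A^{-1/\alpha}$. Hence $\nu_\phi\le A^{1/\alpha}\sigma$,
which proves the claim for $\nu_\phi$.
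\end{proof}

\section{The limit of the anti-canonical rings}\label{sec:ring}

In Sections \ref{sec:ring}--\ref{sec:limit} we fix a sequence $(X_i,\phi_i)$ as
in Theorem \ref{thm:compact} and put $\nu_i:=e^{-\phi_i}$. We pass to
subsequences freely. By Jensen's inequality we may assume that $\alpha\le1/2$.

The $\alpha$-invariant of $X_i$ is at least $\alpha$. So (B1) gives
$r=r(n,V_0,\alpha)$ such that $-rK_{X_i}$ is a very ample line bundle.
\emph{All levels $m,k$ will be positive multiples of $r$.} We may assume that
the degree $V$ and the numbers $N_m:=h^0(X_i,-mK_{X_i})$ are independent of $i$.
Then
\begin{equation}\label{eq:hilb}
N_m=Vm^n/n!+O(m^{n-1}),
\end{equation}
where the implied constant depends only on $n,V_0,\alpha$.

\subsection{Construction of the ring}

Choose orthonormal bases $(s^{(i)}_{m,a})_a$ of $H^0(X_i,-mK_{X_i})$ with respect
to $(\phi_i,\nu_i)$. Express them in a Borel measurable frame of $-rK_{X_i}$ of
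unit length for $\phi_i$. By \eqref{eq:sections} this gives a map from $X_i$ to
the compact metrizable space
\[
\prod_m\{\xi_m\in\C^{N_m}:\ |\xi_m|^2\le A^{m/\alpha}\}.
\]
We may assume that the images of $\nu_i$ converge weakly to a probability
measure $\nu$. The coordinates $\xi_{m,a}$, $1\le a\le N_m$, are orthonormal in
$L^2(\nu)$. Let $R_m$ be their span and put $R_0:=\C$.

We say that sections $f_i\in H^0(X_i,-mK_{X_i})$ \emph{converge} to $f\in R_m$
if their coefficients in these bases converge. The coefficients of
$s^{(i)}_{m,a}s^{(i)}_{m',b}$ are integrals of fixed continuous functions of
$\xi$, so they converge. The corresponding limit relations hold on the support
of $\nu$. Hence $R:=\bigoplus R_m$ is a graded ring under pointwise
multiplication, and products of convergent sections converge to the product of
the limits. By \eqref{eq:sections} and lower semi-continuity,
\begin{equation}\label{eq:limskoda}
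\int|f|^{-2\alpha/m}d\nu<\infty\quad\text{for }0\ne f\in R_m .
\end{equation}
In particular, such an $f$ is non-zero $\nu$-almost everywhere, and $R$ is an
integral domain.

Embed $X_i$ in $\PP^{N_m-1}$ by the chosen basis. The measures $\nu_i$ then
converge weakly to the image $\nu^{(m)}$ of $\nu$ under $\xi\mapsto[\xi_m]$. Let
$Y_m$ be the Zariski closure of the support of $\nu^{(m)}$. A homogeneous
polynomial in $\xi_m$ is an element of $R$. So it either vanishes on $Y_m$ or is
non-zero $\nu^{(m)}$-almost everywhere. We conclude:

\begin{lem}\label{lem:Y}
The variety $Y_m$ is irreducible and is not contained in a hyperplane. The
measure $\nu^{(m)}$ puts no mass on proper subvarieties of $Y_m$.
\end{lem}

We may also assume that $X_i\subset\PP^{N_m-1}$ converges as a cycle for every
$m$. The limit $Z_m$ has degree $Vm^n$ and its support contains $Y_m$.

\subsection{The degree of $Y_m$}

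\begin{prop}\label{prop:degree}
There is $C_0=C_0(n,V_0,\alpha)\ge1$ such that, for $m\ge C_0$,
\[
\dim Y_m=n,\qquad\deg Y_m\ge(1-C_0/m)Vm^n .
\]
\end{prop}

\begin{proof}
Let $d:=\dim Y_m\le n$. For $m$ large we have $N_m>1$, so $d\ge1$. By Lemma
\ref{lem:Y} and the differentiation theorem for measures on $\R^{2d}$, there is
a smooth point $y\in Y_m$ such that the ball of radius $\epsilon$ around $y$ has
$\nu^{(m)}$-mass at least $c\epsilon^{2d}$ for all small $\epsilon$.

Let $0\neq f\in R_m$, viewed as a linear form, vanish to order $j$ on $Y_m$ at
$y$. The part of the integral \eqref{eq:limskoda} lying over this ball is at
least $c'\epsilon^{2d-2\alpha j/m}$. Hence $j\le dm/\alpha$.

Fix local coordinates on $Y_m$ at $y$, a monomial order refining the total
degree, and $e\in R_m$ with $e(y)\ne0$. Let $\Gamma\subset\Z^d$ be the set of
exponents of the lowest monomials of the functions $f/e$, for $0\ne f\in R_m$.
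Then $\#\Gamma=N_m$ and $\Gamma\subset[0,dm/\alpha]^d$. By \eqref{eq:hilb} this
forces $d=n$ when $m$ is large.

Let $\Pi$ be the convex hull of $\Gamma$. Since $\Pi$ is convex and lies in a
cube of side $nm/\alpha$,
\begin{equation}\label{eq:lattice}
N_m\le\vol(\Pi+[0,1]^n)\le\vol(\Pi)+C(n,\alpha)m^{n-1}.
\end{equation}
The functions $f/e$ embed a neighborhood of $y$, so $\Gamma$ contains $0$ and
the standard basis vectors. By Khovanskii's theorem \cite{kh}, the $p$-fold sum
$\Gamma+\dots+\Gamma$ then has $p^n\vol(\Pi)+o(p^n)$ elements. Each of them is
the lowest exponent of a product of $p$ linear forms, and products with
different lowest exponents are linearly independent on $Y_m$. Thus
$\deg Y_m\ge n!\vol(\Pi)$. Now combine \eqref{eq:hilb} and \eqref{eq:lattice}.
\end{proof}

\section{Integrability of negative powers of the Bergman function}\label{sec:int}

Let $m>2C_0$. By Proposition \ref{prop:degree}, $Y_m$ is a component of $Z_m$ of
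multiplicity one. Let $Y_m^\circ$ be the set of smooth points of $Y_m$ that lie
on no other component of $Z_m$. It is a connected manifold.

Each point of $Y_m^\circ$ has a product neighborhood in $\PP^{N_m-1}$ in which
$Y_m$ is a graph over a ball $\cB\subset\C^n$. For $i$ large, the part of $X_i$
in this neighborhood projects properly to $\cB$ with degree one. So it is also
a holomorphic graph, and these graphs converge to that of $Y_m$. In this way
$\cB$ is a chart on $Y_m$ and on all $X_i$ with $i$ large. We call it a
\emph{common chart}.

Put
\[
\beta_i:=\frac1m\log\sum_a|s^{(i)}_{m,a}|^2,\qquad
w_i:=\phi_i-\beta_i=-\frac1m\log\rho_m(\phi_i,\nu_i).
\]
We have $-w_i\in PSH(\phi_i)$, and $\sup(-w_i)\ge0$ since
$\int\rho_m\,d\nu_i=N_m$. Hence \eqref{eq:sections} and \eqref{eq:skoda} give
\begin{equation}\label{eq:w}
w_i\ge-\alpha^{-1}\log A,\qquad\int e^{\alpha w_i}d\nu_i\le A .
\end{equation}
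The partial $C^0$-estimate is an upper bound on $w_i$. We first prove it along
$Y_m^\circ$. From now on the constants $c,C$ may depend on the sequence, but not
on $i$.

\begin{lem}\label{lem:local}
After passing to a subsequence, $w_i$ is locally uniformly bounded from above
in every common chart.
\end{lem}

\begin{proof}
The currents $T_i:=dd^c\phi_i$ on $X_i$, viewed as closed positive currents of
bidimension $(n-1,n-1)$ on $\PP^{N_m-1}$, have mass $Vm^{n-1}$. We may assume
that they converge to a current $T$.

Consider a common chart. Adding a fixed smooth function to $w_i$ makes it
non-negative and subharmonic on a slightly smaller ball, with Laplacian of
bounded mass. By the Riesz decomposition the sum equals $H_i-P_i$, where
$H_i\ge0$ is harmonic and $P_i\ge0$ is bounded in $L^1$. Suppose that $w_i\le C$
on sets $E_i$ which lie in a fixed compact subset of the chart and satisfy
$\lambda(E_i)\ge c$. Then $\inf_{E_i}H_i$ is bounded. By Harnack's inequality
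$H_i$, and hence $w_i$, is locally uniformly bounded from above in this chart.
Since $Y_m^\circ$ is connected, it is therefore enough to find such sets $E_i$
in one common chart.

By Siu's theorem, the points where $T$ has positive Lelong number form a
countable union of subvarieties of dimension at most $n-1$. By Lemma
\ref{lem:Y} there is a point $y\in Y_m^\circ$ in the support of $\nu^{(m)}$ at
which the Lelong number vanishes. In a common chart around $y$ write
$\nu_i=e^{-\varphi_i}d\lambda$. Here $\varphi_i$ is a local weight of $\phi_i$,
so $dd^c\varphi_i=T_i$. By the local $dd^c$-lemma, on a smaller ball
$\varphi_i=p_i+h_i$, where $h_i$ is pluriharmonic and the psh functions $p_i$
converge in $L^1$ to a potential $p$ of $T$.

The $p_i$ are uniformly bounded from above near $y$, so $e^{-h_i}$ is bounded
in $L^1$ there. It is subharmonic, hence uniformly bounded on a smaller ball.
By Skoda's theorem all powers of $e^{-p}$ are integrable near $y$. The
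semi-continuity theorem of Demailly-Koll\'ar \cite{dk} then shows that
$e^{-p_i}$ is bounded in $L^2$ near $y$. Thus there is a ball $\cB'$ around $y$
such that
\[
\nu_i(E)\le C\lambda(E)^{1/2}\quad\text{for all Borel sets }E\subset\cB'.
\]
Since $y$ is in the support of $\nu^{(m)}$, we have $\nu_i(\cB')\ge2c>0$ for $i$
large. By \eqref{eq:w} there is $M$ with $\nu_i\{w_i>M\}\le c$. The sets
$E_i:=\cB'\cap\{w_i\le M\}$ have $\nu_i(E_i)\ge c$, so they are as required.
\end{proof}

We now fix $m=m(n,V_0,\alpha)$ with $m>C_0\alpha^{-n}$. In particular
$m>2C_0\ge2$. The next result improves the exponent in \eqref{eq:w} from
$\alpha$ to $1$.

\begin{prop}\label{prop:complement}
We have $\int e^{w_i}d\nu_i\le C$. Moreover, there are sections
$s_i\in H^0(X_i,-mK_{X_i})$ of norm one such that the $m$-canonical forms
$s_i^{-1}$ satisfy
\begin{equation}\label{eq:complement}
|s_i^{-1}|^{2/m}\ge c\,\nu_i,\qquad\int_{X_i}|s_i^{-1}|^{2/m}\le C .
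\end{equation}
\end{prop}

\begin{proof}
Put $p:=1/\alpha$. The measure $MA(\beta_i)$ is the normalized Fubini-Study
volume on $X_i$. By Proposition \ref{prop:degree}, some compact subset of
$Y_m^\circ$ carries more than the fraction $1-p^{-n}$ of the volume of $Z_m$. So
Lemma \ref{lem:local} gives $M$ such that, for $i$ large,
\[
MA(\beta_i)\{w_i>M\}<p^{-n}.
\]
Let $\chi_i:=P(p\beta_i-(p-1)\phi_i)$ and $u_i:=\chi_i-\phi_i\le-pw_i$. By Lemma
\ref{lem:env}, the probability measure $MA(\chi_i)$ is carried by
$\{u_i=-pw_i\}$ and gives mass less than one to $\{w_i>M\}$. Hence
$\sup u_i\ge-pM$. The Skoda inequality for $u_i$ yields
\[
\int e^{w_i}d\nu_i\le\int e^{-\alpha u_i}d\nu_i\le Ae^M .
\]

For a non-zero section $s$ we have $|s^{-1}|^{2/m}=|s|_{\phi_i}^{-2/m}\nu_i$. By
unitary invariance, the average of $|s(x)|_{\phi_i}^{-2/m}$ over the unit sphere
in $H^0(X_i,-mK_{X_i})$ equals $\kappa e^{w_i(x)}$. Here $\kappa$ depends only on
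$m$ and $N_m$, and it is finite since $m>1$. So some $s_i$ on the sphere
satisfies the second inequality in \eqref{eq:complement}. The first follows
from \eqref{eq:sections}.
\end{proof}

\section{The limit variety (proofs of Theorems \ref{thm:main} and
\ref{thm:compact})}\label{sec:limit}

\subsection{Degenerations over a curve}

The following proposition is independent of the previous sections.

\begin{prop}\label{prop:curve}
Let $\cC$ be a smooth affine curve, $0\in\cC$, and let
$\cZ\subset\PP^N\times\cC$ be a closed subvariety, flat over $\cC$. Let $\ell$
be a linear form with coefficients in $\OO(\cC)$, $\theta$ a rational relative
$m$-canonical form on $\cZ$, and $k$ a positive integer. Assume:
\begin{enumerate}
\item[(i)] For $c\ne0$ the fiber $Z_c$ is a normal variety, on which $\ell$ and
$\theta$ have non-zero restrictions with
$-\frac1m\dv\theta_c=\frac1k\{\ell_c=0\}$ and $\int_{Z_c}|\theta_c|^{2/m}<\infty$.
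\item[(ii)] $Z_0$ has a component $Y$ of multiplicity one, at whose generic
point $\ell$ and $\theta$ are regular and non-vanishing, and
$\int_Y|\theta_0|^{2/m}<\infty$.
\end{enumerate}
Then, after shrinking $\cC$, there is a normal variety $\cX$, projective over
$\cC$ and equal to $\cZ$ over $\cC\setminus0$, such that $-K_\cX$ is
$\Q$-Cartier and ample over $\cC$ and the central fiber $X_0$ is the birational
transform of $Y$. Moreover $X_0$ is a $\frac1m$-lc Fano variety. The closure
$\cD$ in $\cX$ of the divisor $\frac1k\{\ell=0\}$ over $\cC\setminus0$ restricts
on $X_0$ to $D_0:=-\frac1m\dv\theta_0$.
\end{prop}

\begin{proof}
We shrink $\cC$ whenever convenient. Let $\zeta\in\OO(\cC)$ vanish only at $0$,
with $d\zeta$ nowhere zero. Let $\cW\to\cZ$ be a log resolution, with central
fiber $W_0$, and keep the letter $Y$ for the strict transform. On $\cW$ put
\[
\Theta:=\theta\wedge(d\zeta/\zeta)^m,\qquad B:=-\tfrac1m\dv\Theta,\qquad
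H:=\tfrac1k\{\ell=0\}.
\]
Let $E_1,\dots,E_J$ be the prime divisors other than $Y$ that are exceptional
over $\cZ$ or contained in $W_0$. We may assume that $Y$, $H$ and the $E_j$
together have simple normal crossing support, that each $E_j$ lies in $W_0$ or
dominates $\cC$, and that $H-E$ is ample over $\cC$ for some $\Q$-divisor $E$
supported on $\bigcup E_j$.

We have $K_\cW+B\sim_\Q0$, and $B-H-Y$ is supported on $\bigcup E_j$. By (i),
the components of $B$ that dominate $\cC$ have coefficients less than one. The
coefficient of $Y$ is one and the residue of $\Theta$ along $Y$ is $\theta_0$.
So by (ii) all other components that meet $Y$ have coefficients less than one.
We also note that
\begin{equation}\label{eq:h0}
H^0(\cW,E')=\OO(\cC)\quad\text{for every divisor }E'\ge0\text{ supported on }
\textstyle\bigcup E_j .
\end{equation}
Indeed, a section is a rational function which is constant on the normal
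varieties $Z_c$ and has no pole along $Y$.

\emph{Step 1: all coefficients of $B-Y$ are less than one.} Put
$B':=B+\eta W_0-\epsilon(H-E)$, with rational $0<\epsilon\ll\eta\ll1$. Write
$\lfloor B'\rfloor=S-S'$, where $S,S'\ge0$ have no common components. The
support of $S$ consists of the components of $B$ with coefficient at least one,
and it lies in $W_0$. The divisor $S'$ is supported on $\bigcup E_j$. Since
\[
S'-S\sim_\Q K_\cW+(B'-\lfloor B'\rfloor)+\epsilon(H-E),
\]
Kawamata-Viehweg vanishing gives $H^1(\cW,S'-S)=0$. By \eqref{eq:h0}, the
restriction map $\OO(\cC)\to H^0(S,\OO_S(S'))$ is surjective.

If $S$ were disconnected, the section equal to $1$ on one connected component
and to $0$ on the others would come from some $f\in\OO(\cC)$. Then $f(0)$ would
equal both $1$ and $0$. So $S$ is connected. Since $Y$ meets no other component
of $S$, we get $S=Y$.

\emph{Step 2: contracting the $E_j$.} Let $\Delta:=B_++\epsilon\sum E_j$, where
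$B_+$ is the effective part of $B$ and $\epsilon>0$ is small and rational. By
Step 1, the pair $(\cW,\Delta-\epsilon'W_0)$ is klt for rational
$0<\epsilon'\ll\epsilon$. Its boundary is big over $\cC$, since its support
contains that of $H$. Its log canonical divisor is $\Q$-linearly equivalent to
$\Delta-B$, which is effective with support $\bigcup E_j$. By \eqref{eq:h0} this
support is the stable base locus. So the log terminal model
$\cW\dashrightarrow\cX'$ over $\cC$, given by (B3), contracts precisely the
$E_j$.

On $\cX'$ we have $-\frac1m\dv\Theta=Y'+\cD'$. Here $Y'$ is the transform of $Y$
and is the whole central fiber, and $\cD'\ge0$ is the transform of $H$. The pair
$(\cX',Y'+\cD')$ has the same discrepancies as $(\cW,B)$, since both are defined
by $\Theta$. By Step 1 it is plt.

\emph{Step 3: the ample model.} For small rational $\epsilon>0$ the pair
$(\cX',(1+\epsilon)\cD')$ is klt. Its log canonical divisor is $\Q$-linearly
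equivalent to the big divisor $\epsilon\cD'$. Let $\cX$ be its log canonical
model over $\cC$. Over $\cC\setminus0$, the varieties $\cX'$ and $\cZ$ are
isomorphic in codimension one and $\cD'$ corresponds to an ample divisor on
$\cZ$. So $\cX=\cZ$ there. The map $\cX'\dashrightarrow\cX$ extracts no divisor,
so $X_0$ is the transform of $Y$.

The divisor $\cD\sim_\Q-K_\cX$ is $\Q$-Cartier and ample, and $(\cX,X_0+\cD)$ is
plt for the same reason as before. Since $X_0$ is a Cartier divisor, adjunction
\cite[Section 5.4]{km} shows that $X_0$ is normal, that
$-K_{X_0}=-K_\cX|_{X_0}$ is ample, and that $(X_0,\cD|_{X_0})$ is klt with
$\cD|_{X_0}=D_0$. The log discrepancies of $(X_0,D_0)$ are then at least $1/m$,
and hence so are those of $X_0$.
\end{proof}

\subsection{Irreducibility of the limit cycle}

We return to the sequence $(X_i,\phi_i)$ and the level $m$ of Proposition
\ref{prop:complement}. By (B2) we can fix a multiple $k$ of $(n+1)m^2$ such that
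$-kK$ is a very ample line bundle on every $\frac1m$-lc Fano variety of
dimension $n$. This $k$ depends only on $n,V_0,\alpha$. From now on $X_i$ is
embedded in $\PP^{N_k-1}$. Since $k>2C_0$, the variety $Y_k$ is a component of
$Z_k$ of multiplicity one.

\begin{prop}\label{prop:irr}
$Y_k$ is a Fano variety, embedded by $|-kK_{Y_k}|$, and $Z_k=Y_k$.
\end{prop}

\begin{proof}
\emph{Step 1: the limit of the forms $s_i^{-1}$.} We may assume that $s_i$
converges to a non-zero element of $R_m$. Since $\dim Y_m=n$, there are
$x_0,\dots,x_n\in R_m$ such that the ratios $z_j:=x_j/x_0$ are algebraically
independent. Let $x_j^{(i)}$ be the sections on $X_i$ with the same
coefficients, and $z_j^{(i)}$ their ratios. The Jacobian
\[
J_i:=(x_0^{(i)})^{n+1}\,dz_1^{(i)}\wedge\dots\wedge dz_n^{(i)}
\]
is a holomorphic section of $-((n+1)m-1)K_{X_i}$ on the regular locus. It is
non-zero for $i$ large, as one sees in a common chart. We have
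\[
s_i^{-1}=\frac{(x_0^{(i)})^{(n+1)m}}{s_iJ_i^m}\,
(dz_1^{(i)}\wedge\dots\wedge dz_n^{(i)})^m,
\]
where the numerator and the denominator are sections of $-(n+1)m^2K_{X_i}$.

Rescale the denominator to have norm one; we may assume that it converges. Then
multiply the numerator, the denominator and the $x_j^{(i)}$ by powers of
$x_0^{(i)}$, so that they become sections of $-kK_{X_i}$. This gives linear forms
$a^{(i)},b^{(i)},y^{(i)}_0,\dots,y^{(i)}_n$ on $\PP^{N_k-1}$ and constants
$c_i>0$ such that $s_i^{-1}=c_i\theta_i$, where $\theta_i$ is given on $X_i$ by
\begin{equation}\label{eq:theta}
\theta=\frac ab\Big(d\frac{y_1}{y_0}\wedge\dots\wedge d\frac{y_n}{y_0}\Big)^m .
\end{equation}
Let also $\ell^{(i)}$ be the linear form $s_i^{k/m}$. Since $R$ is a domain, all
these linear forms have non-zero limits. The limits define, by
\eqref{eq:theta}, a non-zero rational $m$-canonical form $\theta_\infty$ on
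$Y_k$.

There is a Zariski open set $Y'\subset Y_k^\circ$ on which $\theta_\infty$ is
regular and non-vanishing, and on which $\theta_i\to\theta_\infty$ locally
uniformly in common charts. By Lemma \ref{lem:Y}, one of these charts has a
compact subset whose $\nu_i$-mass is bounded from below. So
\eqref{eq:complement} shows that $c_i$ is bounded away from $0$ and $\infty$.
By \eqref{eq:complement} and Fatou's lemma,
\begin{equation}\label{eq:finite}
\int_{Y_k}|\theta_\infty|^{2/m}<\infty .
\end{equation}

\emph{Step 2: replacing the sequence by a curve.} The varieties
$X_i\subset\PP^{N_k-1}$ all have the same Hilbert polynomial. Together with the
$n+4$ linear forms above, $X_i$ defines a point $q_i$ in the product of a
Hilbert scheme and an affine space. We may assume that $q_i\to q_\infty$. The
cycle of the scheme given by $q_\infty$ is $Z_k$.

Let $Q$ be minimal among the Zariski closed sets that contain $q_i$ for
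infinitely many $i$. Then $Q$ is irreducible, it contains $q_\infty$, and the
points $q_i\in Q$ are Zariski dense in it. Each $q_i$ satisfies condition (i) of
Proposition \ref{prop:curve}, with $\theta$ given by \eqref{eq:theta}.

It follows that (i) holds on a non-empty Zariski open set $Q^\circ\subset Q$.
Indeed, being a normal variety is an open condition in a flat projective
family. Moreover, a log resolution of the generic fiber and of the divisors of
$\theta$ and $\ell$ spreads out to a simultaneous log resolution over an open
subset of $Q$. Over this subset the coefficients of the two divisors are
constant, and they decide whether (i) holds.

Choose a smooth affine curve $\cC$ and a morphism $\cC\to Q$ which maps $0$ to
$q_\infty$ and $\cC\setminus0$ into $Q^\circ$ (a constant map if $Q$ is a
point). Let $\cZ\to\cC$ be the pull-back of the universal family. It is flat
with integral general fiber, hence a variety. By \eqref{eq:finite}, condition
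(ii) holds with $Y=Y_k$ and $\theta_0=\theta_\infty$. Let $\cX$, $\cD$, $X_0$ and
$D_0$ be given by Proposition \ref{prop:curve}.

\emph{Step 3: $Y_k$ is isomorphic to $X_0$.} By the choice of $k$, the divisor
$kD_0\sim-kK_{X_0}$ is Cartier and very ample. On $Z_c$ we have
$-kK_{Z_c}\sim\OO(1)$ for $c\ne0$. By flatness, the polynomials
$\chi(X_0,jkD_0)$ and $\chi(Z_c,\OO(j))$ agree for sufficiently divisible $j$,
hence for all $j$. Using Kawamata-Viehweg vanishing, we get
\[
h^0(X_0,kD_0)=N_k,\qquad(kD_0)^n=Vk^n .
\]
The $N_k$ rational functions $\xi_{k,a}/\ell$ on $\cX$ have no pole along $X_0$,
and their poles are bounded by $k\cD$. They restrict to elements of
$H^0(X_0,kD_0)$. These are linearly independent because $Y_k$ lies in no
hyperplane, so they form a basis. The embedding of $X_0$ by this basis has image
$Y_k$. In particular $\deg Y_k=Vk^n=\deg Z_k$, so $Z_k=Y_k$.
\end{proof}

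\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Let $\beta_i$ and $w_i$ be defined as in Section \ref{sec:int}, now at level $k$.
We claim that, along a subsequence, $w_i\le C$ on all of $X_i$.

Choose linear forms $l_0,\dots,l_n$ without common zeros on $Y_k$. By
Proposition \ref{prop:irr}, the sets $X_i$ converge to $Y_k$ in the Hausdorff
sense. So for $i$ large, $\pi:=[l_0:\dots:l_n]$ is a finite map $X_i\to\PP^n$, and
\[
w_i':=k\phi_i-\log\sum_j|l_j|^2=kw_i+O(1)
\]
uniformly on $X_i$. The function $w_i'$ is $\pi^*\omega_{FS}$-psh. Its maximum
over the fibers of $\pi$ is bounded and $\omega_{FS}$-psh off the branch locus.
It therefore extends to an $\omega_{FS}$-psh function $W_i$ on $\PP^n$.

Take a closed ball in $\PP^n$ which does not meet the image of the singular
locus of $Y_k$. Its preimage in $Y_k$ is a compact subset of $Y_k^\circ$. By
Lemma \ref{lem:local} at level $k$, we have $W_i\le C$ on this ball. The
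sup-normalized $\omega_{FS}$-psh functions form a compact set in $L^1(\PP^n)$,
so $W_i\le C'$ on $\PP^n$. Hence $w_i\le C''$ almost everywhere. Since $\phi_i$
is psh and $\beta_i$ is continuous, the bound holds everywhere. This proves the
claim.

Thus every sequence of pairs has a subsequence along which $\inf\rho_k$ is
bounded away from zero. Together with \eqref{eq:sections} this proves (1).

For (2), put $X_\infty:=Y_k$. We may assume that the constants $c_i$ in the proof
of Proposition \ref{prop:irr} converge. Write
$s^{(i)}_{k,a}=(\xi_{k,a}/\ell^{(i)})(c_i\theta_i)^{-k/m}$. In common charts on
$Y'$, these sections converge to a basis of $H^0(X_\infty,-kK_{X_\infty})$. So
$\beta_i$ converges there to a continuous metric $\beta_\infty$ on
$-K_{X_\infty}$. As $w_i$ is uniformly bounded, a subsequence of $\phi_i$
converges in $L^1_{loc}(Y')$ to a psh metric $\phi_\infty=\beta_\infty+O(1)$. It
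extends to $X_\infty$ by normality. Finally, $e^{-\phi_\infty}=\nu^{(k)}$ on $Y'$,
and this measure has mass one by Lemma \ref{lem:Y}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The statement is unchanged if a constant is added to $\phi$. So Theorems
\ref{thm:skoda} and \ref{thm:compact} give the bounds for
$\rho_k(\phi,\nu_\phi)$. By \eqref{eq:sections}, the $L^2$-norms on
$H^0(X,-kK_X)$ defined by $\nu_\phi$ and by $MA(\phi)$ are both uniformly
equivalent to the sup-norm. Since $\rho_k(x)=\sup_s|s(x)|^2_\phi/\|s\|^2$, the two
Bergman functions are uniformly comparable.
\end{proof}

\section{Applications to Monge-Amp\`ere equations}

\subsection{Mean field equations (proof of Corollary \ref{cor:bm})}

Put $\phi_j:=\phi_0+u_j$. Let $\sigma_j$ be the probability measure proportional
to $e^{-\gamma\phi_j-(1-\gamma)\phi_0}=e^{-\gamma u_j}e^{-\phi_0}$. The volume
forms $e^{-\phi_0}$ and $dV$ are comparable, so the hypotheses give
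$MA(\phi_j)\le C\Lambda^2\sigma_j$. Thus \eqref{eq:hyp} holds uniformly, with
$t=\gamma$, $\psi=\phi_0$ and $q=2$. The first claim is then Theorem
\ref{thm:main}.

For the second claim, multiply the basis $(s_a^{(j)})$ by $e^{-k\sup u_j/2}$.
The supremum of $\sum_a|s_a^{(j)}|^2e^{-k\phi_0}$ is then bounded away from $0$
and $\infty$. Along a subsequence these sections converge to sections $s_a$, not
all zero. Passing to the limit in the first claim finishes the proof. \qed

\subsection{Almost K\"ahler-Einstein varieties (proof of Corollary
\ref{cor:ke})}

Condition \eqref{eq:hyp} holds uniformly with $t=1$. So Theorems
\ref{thm:skoda} and \ref{thm:compact} give a limit $(X_\infty,\phi_\infty)$. In a
common chart on $Y'$, the local weights $\varphi_i$ are locally uniformly
bounded and converge in $L^1_{loc}$ to $\varphi_\infty$. They satisfy
$(dd^c\varphi_i)^n=g_i\,d\lambda$, where, along a subsequence,
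$g_i=VF_ie^{-\varphi_i}$ tends to $Ve^{-\varphi_\infty}$ almost everywhere.

The psh functions $(\sup_{j\ge i}\varphi_j)^*$ decrease to $\varphi_\infty$, and
their Monge-Amp\`ere measures dominate $(\inf_{j\ge i}g_j)\,d\lambda$. By the
Bedford-Taylor convergence theorem, $MA(\phi_\infty)\ge e^{-\phi_\infty}$ on
$Y'$. Both sides are probability measures carried by $Y'$, so they are equal.
\qed

\end{document}
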